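# A linear bound for definite intersection forms in terms of the correction term

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth negative-definite four-manifold bounded by a rational homology sphere $Y$. We prove that, after its $\langle-1\rangle$ summands are removed, the intersection form of $X$ has rank at most $\frac{27}{2}\max_{\mathfrak t}d(Y,\mathfrak t)$. Hence $Y$ bounds only finitely many definite forms up to stabilization, as conjectured by Choe and Park. The proof answers a 1995 question of Elkies on lattices with long shadows, with a bound that is optimal up to the factor $27/23$.

## 1. Introduction

All lattices are integral and positive definite, and $x^2=x\cdot x$ is the norm. A lattice is *reduced* if it has no vector of norm 1. Every lattice is uniquely $\mathbb Z^a\oplus\Lambda$ with $\Lambda$ reduced. A *characteristic covector* of $\Lambda$ is a $\xi\in\Lambda^*$ with $\xi\cdot x\equiv x^2\pmod 2$ for all $x\in\Lambda$. If $L$ is unimodular of rank $n$, its shortest characteristic vectors have norm $n-8k(L)$, where the integer $k(L)$ is additive under orthogonal sums.

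Let $X$ be a smooth, compact, oriented, negative-definite four-manifold whose boundary $Y$ is a rational homology sphere. Ozsváth and Szabó [OS, Theorem 9.6] proved that every $\mathrm{Spin}^c$ structure $\mathfrak s$ on $X$ satisfies
$$c_1(\mathfrak s)^2+b_2(X)\le 4d(Y,\mathfrak s|_Y).\tag{1}$$
For $Y=S^3$ this gives Donaldson's diagonalization theorem. For general $Y$ it has not been known whether the rank of the reduced part of the form is bounded at all.

### Previous results

Let $N_k$ be the supremum of the ranks of reduced unimodular lattices with $k(L)\le k$.

- Elkies [E1, E2] proved that $k(L)\ge0$, $N_0=0$ and $N_1=23$. He asked whether every $N_k$ is finite.
- Gaulter [G1, G2] proved $N_2\le89$ and $N_3\le 8\,388\,630$. Nebe and Venkov [NV] obtained the bound 46 for $k=2$ when there are no vectors of norm 2. For $k\ge4$ only special classes of lattices had been treated; see [EH].
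- Owens and Strle [OwS] showed that a lattice of rank $n$ and determinant $\delta$ has a characteristic covector of norm at most $n-1+1/\delta$.
- Choe and Park [CP] conjectured that every rational homology sphere bounds only finitely many negative-definite forms, up to $\langle-1\rangle$ summands. They proved this when $Y$ is spherical or also bounds a positive-definite manifold. For integral homology spheres with $d(Y)\le6$ it follows from the results above.

### New results

**Theorem A.** *For $X$ and $Y$ as above, write $(H_2(X;\mathbb Z)/\mathrm{Tors},-Q_X)=\mathbb Z^a\oplus\Lambda$ with $\Lambda$ reduced. Then*
$$\operatorname{rk}\Lambda\le\frac{27}{2}\max_{\mathfrak t\in \mathrm{Spin}^c(Y)}d(Y,\mathfrak t).$$
*In particular, the conjecture of Choe and Park holds.*

Linear growth is optimal: the connected sum of $k$ Poincaré spheres has $d=2k$ and bounds $-E_8^k$.

**Theorem B.**

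1. *For every $k\ge0$ we have $23k\le N_k\le27k$. In particular $N_2\le54$. Moreover $N_3\le79$.*
2. *An indecomposable unimodular lattice $L$ of rank $n$ satisfies $n\le24k(L)+2+2\log n$.*
3. *Every reduced lattice of rank $n$, of any determinant, has a characteristic covector of norm at most $19n/27$.*

The key observation (§2) is that a unimodular lattice defines a theta divisor with a point of multiplicity at least $n-12k(L)$. We then prove and apply the following bound. Put $h(m)=\sum_{i=4}^{m+2}1/i$, so that $h(m)\le\log m$.

**Theorem C.** *Let $(A,\Theta)$ be a complex principally polarized abelian variety of dimension $g\ge2$ with $\Theta$ irreducible. If $\Theta$ has a point of multiplicity at least $m\ge1$, then*
$$m\le \frac g2+1+h(m).$$

The conjectured bound is $(g+1)/2$, which we do not prove. It is known for $g\le5$ (Casalaina-Martin) and for isolated singularities (Mustață–Popa); see [MP]. The recent preprints of Meng–Popa [MP] and Huang–Jiang [HJ] relate singularities of $\Theta$ to generic vanishing for ideal sheaves, and they prompted the approach of §3. I have not compared the arguments in detail and claim no novelty for §3. No result of those preprints is assumed.

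Section 7 gives a second, elementary proof that $N_k$ is finite, independent of Theorem C.

## 2. From characteristic vectors to theta divisors

Let $L$ be unimodular of rank $n$, let $k=k(L)$, and let $w$ be a shortest characteristic vector. For $\operatorname{Im}\tau>0$ and $z\in L\otimes\mathbb C$, put
$$\vartheta(\tau,z)=\sum_{s\in L+w/2}\exp\big(\pi i\tau s^2+2\pi i\,s\cdot(z+w/2)\big).$$
Since $L=L^*$, the form on $L$ defines a principal polarization on $A_\tau=(L\otimes\mathbb C)/(L+\tau L)$. The function $\vartheta(\tau,\cdot)$ is a Riemann theta function with characteristic, so its divisor $\Theta_\tau$ is a theta divisor.

**Lemma 1.** *For every $\tau$, $\operatorname{mult}_0\Theta_\tau\ge n-12k$.*

*Proof.* Each $s\in L+w/2$ has $s^2\in w^2/4+2\mathbb Z$. This and Poisson summation give
$$\vartheta(\tau+1,z)=e^{\pi iw^2/4}\vartheta(\tau,z),\qquad
\vartheta(-1/\tau,z/\tau)=\zeta\,(\tau/i)^{n/2}e^{\pi iz^2/\tau}\vartheta(\tau,z),$$
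where $\zeta^4=1$.

Let $\vartheta_m$ be the homogeneous term of lowest degree $m$ in $z$ that does not vanish identically in $(\tau,z)$. Choose $z_0$ with $f(\tau)=\vartheta_m(\tau,z_0)\not\equiv0$. Comparing terms of degree $m$ shows that $f^8$ is a modular form of weight $4n+8m$ for $SL_2(\mathbb Z)$.

Since $s^2\ge(n-8k)/4$, the form $f^8$ has order at least $n-8k$ in $e^{2\pi i\tau}$. The valence formula gives $n-8k\le(4n+8m)/12$, that is, $m\ge n-12k$. ∎

**Lemma 2.** *If $L$ is indecomposable and $\tau$ is transcendental, then $\Theta_\tau$ is irreducible.*

*Proof.* The curve $\mathbb C/(\mathbb Z+\tau\mathbb Z)$ has endomorphism ring $\mathbb Z$, so $\operatorname{End}(A_\tau)=\operatorname{End}_{\mathbb Z}(L)$. If $\Theta_\tau$ is reducible, the classical decomposition theorem splits $(A_\tau,\Theta_\tau)$ as a polarized product. Projection to a factor is then a nontrivial self-adjoint idempotent of $L$, which splits $L$ orthogonally. ∎

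## 3. Subschemes and the linear systems $|2\Theta|$

In §§3–4, $(A,\Theta)$ is as in Theorem C and $\equiv$ denotes numerical equivalence. We use two results of Mukai [Hu, Chapter 9]:

- The Fourier–Mukai transform $F\mapsto\widehat F$ is an equivalence of derived categories. In particular, if $H^*(F\otimes P)=0$ for all $P\in\operatorname{Pic}^0(A)$, then $F=0$.
- In rational cohomology, $\operatorname{ch}_j(\widehat F)$ corresponds to $\pm\operatorname{ch}_{g-j}(F)$ under Poincaré duality.

Call a closed subscheme $\emptyset\ne Z\subsetneq A$ *good* if $H^i(I_Z\otimes M)=0$ for all $i>0$ and all line bundles $M\equiv2\Theta$.

**Lemma 3.** *Let $Z$ be good and let $\mathcal L=\mathcal O(\Theta+b)$, where $\Theta+b$ is a translate of $\Theta$ that does not contain the scheme $Z$. Then $H^*(I_Z\otimes\mathcal L)=0$.*

*Proof.* Let $a:A\times A\to A$ be addition, and let $\sigma$ exchange the factors. Since $a\sigma=a$, the involution $\sigma$ acts on direct images under $a$ of external squares.

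The restriction of $\mathcal L\boxtimes\mathcal L$ to each fibre of $a$ is numerically $2\Theta$. Hence $E=Ra_*(\mathcal L\boxtimes\mathcal L)$ is a vector bundle. For $P\in\operatorname{Pic}^0(A)$, the space
$$H^*(E\otimes P)=H^*(\mathcal L\otimes P)^{\otimes2}$$
is one-dimensional with trivial $\sigma$-action. So the anti-invariant summand of $E$ has zero Fourier–Mukai transform, and $\sigma$ acts trivially on $E$.

Put $G=\mathcal L|_Z$. The sheaf $(I_Z\otimes\mathcal L)\boxtimes\mathcal L$ is flat over $A$ via $a$. It has no higher direct images, because $Z$ is good. Therefore $Ra_*(G\boxtimes\mathcal L)$ is a sheaf in degree zero, and it is a quotient of $E$. Consider
$$u:\ Ra_*(G\boxtimes\mathcal L)\longrightarrow Ra_*(G\boxtimes G)\xrightarrow{\,1-\sigma\,}Ra_*(G\boxtimes G).$$
The source is a sheaf and the target lies in nonnegative degrees. So $u$ is determined by the induced map on cohomology sheaves in degree zero. That map vanishes after composition with the surjection from $E$. Hence $u=0$.

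Let $e\in H^0(G)$ be the restriction of a nonzero section of $\mathcal L$. By hypothesis $e\ne0$. Taking global cohomology in $u=0$ gives $x\otimes e=e\otimes x$ for all $x\in H^*(G)$. Thus $H^*(G)=\mathbb Ce$, and $H^*(\mathcal L)\to H^*(G)$ is an isomorphism. ∎

The next lemma is classical; see [D, Chapter 8].

**Lemma 4.** *Let $W,V$ be irreducible subvarieties of an abelian variety. If $S=W-V$ has finite stabilizer, then $\dim S=\dim W+\dim V$.*

*Proof.* Otherwise, for each smooth point $s\in S$ there is an irreducible curve $C\subset W$ with $C-s\subset V$. For $y\in C$, the curve $C-(y-s)$ lies in $S$ and passes through $s$. So $T_sS$ contains every tangent line of $C$. It therefore contains the tangent space of the nonzero abelian subvariety generated by $C-C$.

There are only countably many abelian subvarieties. So a single $B\ne0$ satisfies $T_0B\subset T_sS$ at all smooth points $s$. Then $B$ stabilizes $S$, a contradiction. ∎

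The Chern character argument below follows Pareschi and Popa [PP].

**Lemma 5.** *Let $Z$ be good.*

1. *If $Z$ is finite, it has length one.*
2. *Suppose that, outside a finite set, $Z$ coincides with an irreducible variety $W$ of dimension $e\ge1$, and that $W$ is normal outside a finite set. Put $c=g-e$ and let $W^\nu$ be the normalization. Then*
$$K_{W^\nu}\cdot\Theta^{e-1}\ \ge\ \frac{2c}{c+1}\,(\Theta^e\cdot W).$$

*Proof.* Let $F=I_Z(\Theta)$ and $V=\{b\in A:Z\subset\Theta+b\}$. Identify $A$ with $\operatorname{Pic}^0(A)$ by the polarization. By Lemma 3, $\widehat F$ is supported on $V$. Thus $V$ is nonempty, and it is a proper closed subset since $Z\neq\emptyset$. Let $v\ge1$ be its codimension.

For $j<v$ we have $\operatorname{ch}_j(\widehat F)=0$, hence $\operatorname{ch}_{g-j}(F)=0$. By Riemann–Roch, for every divisor $H$,
$$\chi\big(\mathcal O_Z(\Theta+tH)\big)=\frac{(\Theta+tH)^g}{g!}\pmod{t^v}\tag{2}$$
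as polynomials in $t$. Setting $t=0$ proves part 1.

Let $\pi:A\to A'$ be a quotient of dimension $g'$, and take $H$ to be the pullback of an ample divisor. The left side of (2) has degree at most $\dim\pi(Z)$. The right side has positive coefficients in all degrees up to $g'$. Hence
$$\dim\pi(Z)\ge\min(v-1,g').\tag{3}$$

Now assume the hypothesis of part 2. Choose a component $V_0$ of $V$ of codimension $v$, and put $S=W-V_0\subset\Theta$. Let $B$ be the identity component of the stabilizer of $S$, and take $A'=A/B$.

Since $\dim\pi(W)\le\dim\pi(S)<g'$, inequality (3) gives $\dim\pi(W)\ge v-1$. Also $\dim\pi(V_0)\ge g'-v$. By Lemma 4, $\dim\pi(S)\ge g'-1$. So $S$ is a divisor, and $S=\Theta$ because $\Theta$ is irreducible. As $\Theta$ is ample, $B=0$. Lemma 4 now gives $e+(g-v)=g-1$, so $v=e+1$.

The Hilbert polynomial of $Z$ has degree $e$, so (2) with $H=\Theta$ determines it:
$$\chi(\mathcal O_Z(u\Theta))=\sum_{i=0}^e\binom gi(u-1)^i.\tag{4}$$
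In particular $\Theta^e\cdot W=e!\binom ge$.

Suppose $e\ge2$. The Hilbert polynomials of $Z$ and $W^\nu$ differ by a constant. By Riemann–Roch for a normal variety, the coefficient of $u^{e-1}$ is $-K_{W^\nu}\cdot\Theta^{e-1}/(2(e-1)!)$. Thus (4) gives
$$K_{W^\nu}\cdot\Theta^{e-1}=2(e-1)!\left[e\binom ge-\binom g{e-1}\right]=\frac{2c}{c+1}\,(\Theta^e\cdot W).$$

Suppose $e=1$. Then $\Theta\cdot W=g$. By (3), $W$ lies in no translate of a proper abelian subvariety. So $W^\nu$ has genus at least $g$, and $\deg K_{W^\nu}\ge2g-2=\frac{2c}{c+1}g$. ∎

## 4. Proof of Theorem C

Let $\Delta\equiv t\Theta$ be an effective $\mathbb Q$-divisor on $A$. Write $\mathcal J(\Delta)$ for its multiplier ideal and $\operatorname{Nklt}(\Delta)$ for the zero set of that ideal. We use these standard facts.

- **(F1) Nadel vanishing** [La, §9.4]. If $t<2$ and $\mathcal J(\Delta)\ne\mathcal O_A$, then $\mathcal J(\Delta)$ defines a good subscheme.
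- **(F2)** [La, §9.3]. If $\operatorname{mult}_x\Delta\ge g+1$, then $\mathcal J(\Delta)\subset\mathfrak m_x^2$.
- **(F3) Bertini** [La, §9.2]. Adding a general member of a linear system, with coefficient less than 1, does not change $\mathcal J(\Delta)$ outside the base locus.

For the last two facts, suppose $(A,\Delta)$ is log canonical on an open set $U$. Let $W$ be the closure of a minimal log canonical centre of $(U,\Delta)$, with $\dim W=e\ge1$.

- **(F4) Normality and tie-breaking** [Ka1; Ko, §8.7]. The variety $W\cap U$ is normal. For every $\varepsilon>0$ there is an effective $\Delta'\equiv t'\Theta$ with $t'<t+\varepsilon$ and $\mathcal J(\Delta')|_U=I_W|_U$.
- **(F5) Subadjunction.** We have $K_{W^\nu}\cdot\Theta^{e-1}\le t\,(\Theta^e\cdot W)$. This is the numerical consequence of Kawamata's theorem [Ka2], in the form that requires log canonicity only at the generic point of $W$ [Ko, §8.6; FH].

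**Proposition 6.** *Let $\Delta\equiv t\Theta$ be effective, with $t<2$.*

1. *If $\operatorname{Nklt}(\Delta)$ is finite, then $\operatorname{mult}_x\Delta<g+1$ for all $x$.*
2. *If $\operatorname{Nklt}(\Delta)$ has positive dimension and codimension $c_0$, then $t\ge2c_0/(c_0+1)$.*

*Proof.* Part 1 follows from (F1), (F2) and Lemma 5(1).

For part 2, let $\lambda\le1$ be the least number for which $\operatorname{Nklt}(\lambda\Delta)$ has positive dimension. It is rational, as one sees on a log resolution. Remove from $A$ the finitely many points that are images of strata of the normal crossing divisor of that resolution. On the remaining open set $U$, the pair $(A,\lambda\Delta)$ is log canonical but not klt, and all its centres have positive dimension.

Let $W$ be the closure of a minimal centre. Its codimension $c$ is at least $c_0$. By (F4) and (F1), there is a good subscheme that agrees with $W$ on $U$, and $W\cap U$ is normal. Lemma 5(2) and (F5) give
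$$t\ge\lambda t\ge\frac{2c}{c+1}\ge\frac{2c_0}{c_0+1}.\qquad∎$$

We apply this to divisors built from derivatives of the theta function, in the spirit of the differentiation method of Ein–Küchle–Lazarsfeld and Nakamaye. Fix $x$ with $\operatorname{mult}_x\Theta\ge m$, and put $\Sigma_j=\{y:\operatorname{mult}_y\Theta\ge j\}$.

**Lemma 7.** *Let $1\le j\le m$ and let $\varepsilon>0$ be rational. For sufficiently large and divisible $N$, there is a linear subsystem of $|N(1+\varepsilon)\Theta|$ with no base points outside $\Sigma_j$, all of whose members have multiplicity at least $N(m-j+1)$ at $x$.*

*Proof.* Let $\mathfrak a$ be the ideal generated by the derivatives of order less than $j$ of a local equation of $\Theta$. Its zero set is $\Sigma_j$, and $\mathfrak a\subset\mathfrak m_x^{m-j+1}$.

Let $\mathcal D$ be the bundle of differential operators $\mathcal O(\Theta)\to\mathcal O(\Theta)$ of order less than $j$. It is an iterated extension of the trivial bundles $\operatorname{Sym}^iT_A$, so it is nef. Applying operators to the theta section gives a surjection $\mathcal D\to\mathfrak a(\Theta)$.

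Let $\mu:\widetilde A\to A$ be the blow-up of $\mathfrak a$, with $\mathfrak a\mathcal O_{\widetilde A}=\mathcal O(-E)$. Then $\mathcal O(\mu^*\Theta-E)$ is a quotient of $\mu^*\mathcal D$, so it is nef. Since $N_0\mu^*\Theta-E$ is ample for large $N_0$, so is $(1+\varepsilon)\mu^*\Theta-E$. Take a large very ample multiple, and use $\mu_*\mathcal O(-NE)=\mathfrak a^N$ for large $N$. ∎

*Proof of Theorem C.* Since $\Theta$ is irreducible, the theorem of Ein and Lazarsfeld [EL] gives $\operatorname{codim}_A\Sigma_j\ge j+1$ for $j\ge2$. Put $c_1=1$ and $c_j=j+1$ for $j\ge2$. Define
$$\gamma_0=0,\qquad \gamma_j=\frac{2c_j}{c_j+1}\quad(j\ge1).$$
This sequence is increasing and stays below 2.

Fix a rational $0<\varepsilon<1$ and put $\Delta_0=0$. For $j=1,\dots,m$, let $D_j$ be $1/N$ times a general member of the system in Lemma 7, and set
$$\Delta_j=\Delta_{j-1}+(1-\varepsilon)(\gamma_j-\gamma_{j-1})D_j\ \equiv\ (1-\varepsilon^2)\gamma_j\Theta.$$

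We show by induction that $\operatorname{Nklt}(\Delta_j)$ is finite. By (F3) it is contained in $\operatorname{Nklt}(\Delta_{j-1})\cup\Sigma_j$. If it had positive dimension, its codimension would be at least $c_j$. Proposition 6(2) would then give $(1-\varepsilon^2)\gamma_j\ge\gamma_j$, which is false.

Proposition 6(1) now gives
$$g+1>\operatorname{mult}_x\Delta_m\ge(1-\varepsilon)\sum_{j=1}^m(\gamma_j-\gamma_{j-1})(m-j+1)=(1-\varepsilon)\sum_{j=1}^m\gamma_j.$$
The last sum equals $2m-1-2h(m)$. Let $\varepsilon\to0$. ∎

## 5. Proof of Theorem B

### Unimodular lattices

Let $L$ be indecomposable and unimodular of rank $n\ge2$. Put $k=k(L)$ and $m=n-12k$. If $m\le0$, all the claimed upper bounds hold. Otherwise Lemmas 1 and 2 and Theorem C give $2m\le n+2+2h(m)$, that is,
$$m-2h(m)\le12k+2.\tag{5}$$
This proves part 2, the case $n=1$ being trivial.

The left side of (5) increases with $m$, and convexity of $1/x$ gives $h(m)\le\log\frac{2m+5}7$. If $n>27k$, then $m\ge15k+1$, so (5) implies
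$$3k-1\le2\log\frac{30k+7}7.$$
At $k=2$ the left side is 5 and the right side is less than $4.6$. The left side grows faster for $k\ge2$. So $n\le27k$ whenever $k\ge2$. Elkies' results give the same bound for $k\le1$.

A reduced unimodular lattice is an orthogonal sum of indecomposable ones of rank at least 2. By additivity, $N_k\le27k$.

For $k=3$, inequality (5) excludes $m\ge44$, since $44-2\log(93/7)>38$. So an indecomposable lattice with $k=3$ has $n\le79$. A decomposable reduced one has $n\le54+23$. Hence $N_3\le79$.

The shorter Leech lattice $O_{23}$ is reduced and has $k=1$ [E2]. Its powers give $N_k\ge23k$. This proves part 1.

### Arbitrary determinant

Let $\Lambda$ be reduced, of rank $n$ and determinant $\delta$. We embed a power of $\Lambda$ with finite index in a *reduced* unimodular lattice. The gluing is quaternionic, as in Zarhin's trick and [OwS]. Tensor powers are added to avoid creating vectors of norm 1.

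Left multiplication by an integer quaternion $\alpha$ is a $4\times4$ integer matrix $M_\alpha$ with $M_\alpha^TM_\alpha=|\alpha|^2I$. Let $c$ be the odd part of $\delta$ and take $\alpha=1+i+cj$. Then $|\alpha|^2=c^2+2$ is prime to $\delta$, and each column of $M_\alpha$ has at least two entries $\pm1$.

Choose $r$ with $2^r>\delta^2$. By the four-square theorem there is an integer quaternion $\beta$ such that $\ell=|\alpha|^{2r}|\beta|^2$ is congruent to $-1$ modulo $\delta$. Put $M=M_\alpha^{\otimes r}\otimes M_\beta$. This matrix has size $N=4^{r+1}$, and $M^TM=\ell I$.

Let $G=\Lambda^*/\Lambda$. For $x\in G^N$, let $\operatorname{wt}(x)$ be the number of nonzero coordinates. We claim that
$$\operatorname{wt}(x)\operatorname{wt}(Mx)\ge2^r\qquad(x\ne0).\tag{6}$$
Induct on the number of factors $M_\alpha$. With no such factor, the claim holds because $M_\beta$ is invertible modulo $\delta$. For the inductive step write $M=M_\alpha\otimes M'$, and split $x$ into four blocks $x_i$.

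- If only one block $x_i$ is nonzero, then $\operatorname{wt}(Mx)\ge2\operatorname{wt}(M'x_i)$.
- Otherwise, let $x_i$ be a nonzero block of least weight. Then $\operatorname{wt}(x)\ge2\operatorname{wt}(x_i)$. Also $\operatorname{wt}(Mx)\ge\operatorname{wt}(M'x_i)$, because $M_\alpha$ is invertible modulo $\delta$.

This proves (6). Now put
$$U=\{(x,y)\in(\Lambda^*)^N\oplus(\Lambda^*)^N:\ y-Mx\in\Lambda^N\}.$$
Inner products in $U$ are congruent modulo $\mathbb Z$ to $(1+\ell)\,x\cdot x'$, so they are integers. The sublattice $\Lambda^{2N}$ has index $\delta^N$, so $U$ is unimodular.

By (6), a vector of $U\setminus\Lambda^{2N}$ has more than $\delta$ nonzero components. Each component lies in $\Lambda^*$, so each nonzero one has norm at least $1/\delta$. Therefore $U$ is reduced.

By part 1, $U$ has a characteristic vector of norm at most $(1-\frac8{27})\,2Nn$. Each of its $2N$ components is a characteristic covector of $\Lambda$. One of them has norm at most $19n/27$. ∎

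## 6. Proof of Theorem A

Let $n=\operatorname{rk}\Lambda$, and take a characteristic covector $\xi$ of $\Lambda$ with $\xi^2\le19n/27$. Then $(1,\dots,1,\xi)$ is a characteristic covector of $\mathbb Z^a\oplus\Lambda$.

The first Chern classes of $\mathrm{Spin}^c$ structures form a coset of $2H^2(X;\mathbb Z)$, and $H^2(X;\mathbb Z)$ surjects onto $\operatorname{Hom}(H_2(X),\mathbb Z)$. So this covector is induced by some $c_1(\mathfrak s)$. By (1),
$$\frac{8n}{27}\le n-\xi^2=c_1(\mathfrak s)^2+b_2(X)\le4d(Y,\mathfrak s|_Y).$$
This is the rank bound.

The exact sequence of $(X,Y)$ shows that $\det\Lambda$ divides $|H_1(Y;\mathbb Z)|$. There are only finitely many lattices of bounded rank and determinant, which proves the finiteness statement. ∎

## 7. An elementary proof that $N_k$ is finite

This argument uses only Lemma 1. It combines the polynomial method, as used for integral lattices in [RS], with Markov's inequality, as used in [NS].

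Let $L$ be reduced and unimodular, with $k=k(L)\ge1$. Let $w$ be a shortest characteristic vector and put $D=w^2=n-8k$. Minimality of $w$ means that $y\cdot(w-y)\le0$ for all $y\in L$. Put
$$Q=\{y\in L:y^2=y\cdot w\},\qquad P(t)=\sum_{y\in Q}t^{y^2}.$$

The shortest vectors of $L+w/2$ are the vectors $y-w/2$ with $y\in Q$. Apply Lemma 1 to the leading Fourier coefficient of $\vartheta$, with $z$ a multiple of $w$. It shows that $P$ vanishes to order at least $D-4k$ at $t=-1$.

The symmetry $y\mapsto w-y$ makes $P$ palindromic of degree $D$. So $P$ is a combination of the polynomials $t^j(1+t)^{D-2j}$, and only $j\le2k$ can occur. That is,
$$P(t)=(1+t)^D\varphi\!\left(\frac t{(1+t)^2}\right),\qquad\deg\varphi\le2k.$$
Since $L$ is reduced, $P(t)=1+O(t^2)$, and hence $\varphi'(0)=-D$.

For $y,z\in Q$ we have $-2y\cdot z=(y+z)\cdot(w-y-z)\le0$. So the polynomial
$$f_y(z)=\prod_{i=0}^{y^2-1}(y\cdot z-i)$$
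is nonzero at $y$ and vanishes at every other $z\in Q$ with $z^2\le y^2$. The $f_y$ are therefore linearly independent. Thus $Q$ has at most $\binom{n+j}j$ elements of norm at most $j$. Summing against $t^j$ gives $P(t)\le(1-t)^{-n}$ for $0\le t<1$, so
$$0\le\varphi\!\left(\frac t{(1+t)^2}\right)\le(1-t^2)^{-D}(1-t)^{-8k}.$$

Suppose $D\ge256k^2$. For $t\le D^{-1/2}$ the right side is at most 6. So $0\le\varphi\le6$ on an interval $[0,u]$ with $1/u\le\frac76\sqrt D$. Markov's inequality, applied to $\varphi-3$, gives
$$D=|\varphi'(0)|\le\frac{6(2k)^2}{u}\le28k^2\sqrt D.$$
In all cases, then, $n\le784k^4+8k$. ∎

## References

- [CP] D. H. Choe and K. Park, *On intersection forms of definite 4-manifolds bounded by a rational homology 3-sphere*, arXiv:1704.04419.
- [D] O. Debarre, *Complex Tori and Abelian Varieties*, SMF/AMS, 2005.
- [E1] N. D. Elkies, *A characterization of the $\mathbb Z^n$ lattice*, Math. Res. Lett. 2 (1995).
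- [E2] N. D. Elkies, *Lattices and codes with long shadows*, Math. Res. Lett. 2 (1995).
- [EH] A.-M. Ernvall-Hytönen, *Some results related to the conjecture by Belfiore and Solé*, arXiv:1303.7460.
- [EL] L. Ein and R. Lazarsfeld, *Singularities of theta divisors and the birational geometry of irregular varieties*, J. Amer. Math. Soc. 10 (1997).
- [FH] O. Fujino and K. Hashizume, *Adjunction and inversion of adjunction*, Nagoya Math. J. 249 (2023).
- [G1] M. Gaulter, *Lattices without short characteristic vectors*, Math. Res. Lett. 5 (1998).
- [G2] M. Gaulter, *Characteristic vectors of unimodular lattices which represent two*, J. Théor. Nombres Bordeaux 19 (2007).
- [HJ] S. Huang and Z. Jiang, *GV-subschemes and hyperelliptic Jacobians*, arXiv:2611.15799.
- [Hu] D. Huybrechts, *Fourier–Mukai Transforms in Algebraic Geometry*, Oxford, 2006.
- [Ka1] Y. Kawamata, *On Fujita's freeness conjecture for 3-folds and 4-folds*, Math. Ann. 308 (1997).
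- [Ka2] Y. Kawamata, *Subadjunction of log canonical divisors II*, Amer. J. Math. 120 (1998).
- [Ko] J. Kollár, *Kodaira's canonical bundle formula and adjunction*, in *Flips for 3-folds and 4-folds*, Oxford, 2007.
- [La] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.
- [MP] F. Meng and M. Popa, *Generic vanishing and singularities of theta divisors*, arXiv:2611.24361.
- [NS] N. Nisan and M. Szegedy, *On the degree of Boolean functions as real polynomials*, Comput. Complexity 4 (1994).
- [NV] G. Nebe and B. Venkov, *Unimodular lattices with long shadow*, J. Number Theory 99 (2003).
- [OS] P. Ozsváth and Z. Szabó, *Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary*, Adv. Math. 173 (2003).
- [OwS] B. Owens and S. Strle, *A characterisation of the $\mathbb Z^n\oplus\mathbb Z(\delta)$ lattice and definite nonunimodular intersection forms*, arXiv:0802.1495.
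- [PP] G. Pareschi and M. Popa, *Generic vanishing and minimal cohomology classes on abelian varieties*, Math. Ann. 340 (2008).
- [RS] O. Regev and N. Stephens-Davidowitz, *A simple proof of a reverse Minkowski theorem for integral lattices*, arXiv:2306.03697.
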